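\documentclass[12pt,centertags]{amsart}
\usepackage{amsmath,amstext,amsthm,a4,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\FR}{FillRad}
\def\mG{\mathcal{G}}
\def\mP{\mathcal{P}}
\def\mR{\mathcal{R}}
\def\bM{\mathbf{M}}
\def\bF{\mathbf{F}}
\def\ep{\varepsilon}

\begin{document}

\title[Positive scalar curvature and filling radius]{Positive scalar curvature and filling radius: the area decreasing case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a positive lower bound on the scalar curvature of a closed manifold bounds the filling radius of the image of its fundamental class under any area decreasing map. This holds in all dimensions $n\geq3$ and with any coefficients, without spin or orientability assumptions.
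\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}\label{s0}

A manifold of large positive scalar curvature is expected to be small, both in terms of lengths and in terms of areas (cf. \cite{Gr17}, \cite{Gr23}). For lengths, Gromov conjectured that its Urysohn width and its filling radius are bounded. This was recently proved by OpenAI \cite{OA1}, \cite{OA2}. For areas, the theorems of Gromov--Lawson \cite{GL83} and Llarull \cite{Ll98} say that such a manifold, if it is spin, has no area decreasing map of non-zero degree to the unit sphere. In this paper, we prove the filling radius bound for area decreasing maps to arbitrary targets.

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq3$, with scalar curvature $k^g$. Let $\lambda(g)$ be the lowest eigenvalue of $-4\Delta+k^g$, so that $\lambda(g)\geq\min k^g$. Let $Y$ be a compact connected Riemannian manifold. A smooth map $f:M\to Y$ is called area decreasing if $|f_*v\wedge f_*v'|\leq|v\wedge v'|$ for all $v,v'\in T_xM$, $x\in M$.

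\begin{defn}[cf. \cite{Gr83}]\label{t0.1}
Embed $Y$ in $L^\infty(Y)$ by $y\mapsto d(y,\cdot)$, and let $\mathcal N_r(Y)$ be its $r$-neighborhood. For an abelian group $\mathbb A$ and $z\in H_j(Y;\mathbb A)$, the filling radius $\FR(z)$ is the infimum of those $r$ for which $z$ vanishes in $H_j(\mathcal N_r(Y);\mathbb A)$.
\end{defn}

Here is our main result.

\begin{thm}\label{t0.2}
There is $C_n>0$, depending only on $n$, with the following property. If $\lambda(g)\geq\sigma>0$, in particular if $k^g\geq\sigma$, then for any area decreasing map $f:M\to Y$, any $\mathbb A$ and any $z\in H_j(M;\mathbb A)$ with $j\geq n-1$,
\begin{align}\label{0.1}
\FR(f_*z)\leq C_n\,\sigma^{-1/2}.
\end{align}
\end{thm}

Thus any metric on $M$ which gives surfaces no more area than $g$ does has filling radius at most $C_n\sigma^{-1/2}$. For $\mathbb A=\mathbf Z_2$, this is predicted by Gromov's conjecture that $M$ can be sliced by surfaces of area at most $C_n/\sigma$, since the area of such a slicing controls the filling radius (cf. \cite[\S3, Conjecture A$_{++}$]{Gr17}). Slicings in dimension three were constructed by Liokumovich and Maximo \cite{LM23}. For $n\geq4$, we know of no proof of (\ref{0.1}) in the literature, even when $M$ is spin.

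The unit sphere $S^j$ is a retract of $\mathcal N_r(S^j)$ for small $r$. Hence, if $\sigma$ exceeds a dimensional constant, area decreasing maps from $M$ to $S^n$ or $S^{n-1}$ vanish on reduced homology with all coefficients. Wang, Wang, Xie and Zhu \cite{WWXZ} removed the spin condition from Llarull's sharp theorem for distance decreasing maps, and record the area decreasing case as open. Our constants are not sharp, and we do not construct the slicings conjectured by Gromov.

If $f$ is distance decreasing, Theorem \ref{t0.2} follows from the width theorem of \cite{OA2}, \cite{OA3}, which we use as stated in Theorem \ref{t1.11}. The difficulty is that an area decreasing map may take short loops to arbitrarily long ones (compare with \cite[Remark 6.2]{GH}). We enlarge the metric until short loops have small real filling area with respect to the original metric. The dual form of this statement is as follows.

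\begin{thm}\label{t0.3}
For any $(M,g)$ and any $B,K>0$, there is a metric $g'\geq g$ with $\lambda(g')\geq\lambda(g)-C_nK^{-2}$ such that every smooth one form $a$ with $|a|_g\leq B$ and $|da|_g\leq1$ satisfies $|a+du|_{g'}\leq K$ for some $u\in C^\infty(M)$.
\end{thm}

Our proof stretches the metric along graphs of prescribed mean curvature while keeping a measure fixed. For graphs of functions, this is the technique of \cite{OA1}, \cite{OA2}, which is related to \cite{SY81} and \cite{P02}. We apply it to forms which are not closed. The main point is that the loss in $\lambda$ must not depend on the number of forms, and for this we adapt the semigroup estimates of \cite{Le94}, \cite{BL96}. We then pass from real to integral fillings by removing balls, in the spirit of \cite{Gr83}, \cite{We05}. All this occupies Section \ref{s1}.

\section{Proof of Theorem \ref{t0.2}}\label{s1}

Section \ref{s1.1} describes the deformations that we use. In Section \ref{s1.2} we reduce Theorem \ref{t0.3} to one small step, which is made in Section \ref{s1.3}. Section \ref{s1.4} deals with integral fillings, and Section \ref{s1.5} completes the proof. Throughout, $C_n$ and $c_n$ denote positive constants depending only on $n$.

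\subsection{Deformations of the weighted scalar curvature}\label{s1.1}

For a smooth positive measure $m=e^{-U}dv_g$, let $\dv_m$ be the divergence with respect to $m$. It does not depend on $g$. Following \cite{P02}, set
\begin{align*}
k^{g,m}=k^g+2\Delta U-|dU|^2,\qquad \Ric_m=\Ric+\nabla dU,\qquad F(g,m)=\int k^{g,m}dm.
\end{align*}
Integration by parts gives $F(g,m)=\int\tr_g\Ric_m\,dm$ and
\begin{align}\label{1.1}
F(g,\mu)=\int\left(k^{g,m}+|dh|^2\right)d\mu\qquad\text{for }\mu=e^hm.
\end{align}
For $V\in C^\infty(M)$, let $\lambda(g,V)$ be the lowest eigenvalue of $-4\Delta+k^g-V$. It is the infimum of $F(g,\mu)-\int Vd\mu$ over smooth positive probability measures $\mu$. By (\ref{1.1}), and by using the square of the first eigenfunction, one has $\lambda(g,V)\geq\Lambda$ if and only if $k^{g,m}\geq\Lambda+V$ for some $m$.

Let $q:[0,\infty)\to(0,\infty)$ be smooth, nondecreasing, and constant near $0$ and near $\infty$. For a one form $\beta$, put $s=|\beta|_g$ and
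\begin{align}\label{1.2}
g'=g+q(s)\,\beta\otimes\beta,\qquad W=\sqrt{1+q(s)s^2},\qquad X=\frac{\sqrt{q(s)}}{W}\,\beta^\sharp.
\end{align}
Then $g'^{-1}=g^{-1}-X\otimes X$ and $|\beta|_{g'}=s/W$. We assume that $r=sW'(s)/W\leq3/2$. For exact $\beta$, the computation in the next lemma is in \cite{OA2}.

\begin{lem}\label{t1.1}
With $H=\dv_mX$, one has
\begin{align}\label{1.3}
k^{g',m}-k^{g,m}\geq2X(H)+H^2-(5q+2sq')|d\beta|_g^2.
\end{align}
If $q=L^2$ is constant and $\nabla$ is the Levi-Civita connection of $g$, then
\begin{align}\label{1.4}
k^{g',m}-k^{g,m}\geq2X(H)+H^2+c_nL^2W^{-2}|\nabla\beta|_{g'}^2-C_nL^2|d\beta|_g^2.
\end{align}
\end{lem}

\begin{proof}
Both statements are trivial in the interior of $\{\beta=0\}$, so by continuity we may assume $\beta\neq0$. For an orthonormal frame with $[e_i,e_j]=\sum c_{ij}^le_l$, one has
\begin{align*}
k^{g,m}=-\sum_iD(e_i)-\frac14\sum_{i,j,l}(c_{ij}^l)^2-\frac12\sum_{i,j,l}c_{ij}^lc_{il}^j,
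\end{align*}
where $D(Z)=2Z(\dv_mZ)+(\dv_mZ)^2$. Take $e_1=e=\beta^\sharp/s$. Replacing $e$ by $e/W$ gives an orthonormal frame of $g'$. As $W^{-2}+|X|^2=1$,
\begin{align*}
D(e)-D(e/W)=D(X)+W^2(e|X|)^2.
\end{align*}
Let $\omega=d\beta$, let $\perp$ denote restriction to $e^\perp$, and let $\Sigma$ be the symmetric part of $(\nabla e)^\perp$. For $j,l>1$, the coefficient $c_{1j}^l$ is divided by $W$, and $c_{jl}^1=-\omega(e_j,e_l)/s$ is multiplied by $W$. The coefficient $c_{1j}^1=-(e_j(s)+\omega(e,e_j))/s$ is increased by $e_j(\log W)=r\,e_j(s)/s$. Therefore
\begin{multline*}
k^{g',m}-k^{g,m}=D(X)+W^2(e|X|)^2+|X|^2|\Sigma|^2-\frac q2|\omega^\perp|^2\\
+\frac r{s^2}\left((2-r)|ds^\perp|^2+2\langle ds^\perp,i_e\omega\rangle\right).
\end{multline*}
The last bracket is at least $\frac14|ds^\perp|^2-4|\omega|^2$, and $r/s^2=(q+sq'/2)/W^2$. This gives (\ref{1.3}). If $q=L^2$, then $|X|=Ls/W$ and $e|X|=Le(s)/W^3$. Since
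\begin{align*}
|\nabla\beta|_{g'}^2\leq W^{-4}e(s)^2+C_n\left(|ds^\perp|^2+s^2|\Sigma|^2+|\omega|^2\right),
\end{align*}
one gets (\ref{1.4}).
\end{proof}

\begin{lem}\label{t1.2}
For any smooth one form $b$ and any $\vartheta>0$, there is $u\in C^\infty(M)$ such that $\beta=b+du$ satisfies $\dv_mX=\vartheta u$. If $b=d\psi$ with $0\leq\psi\leq1$, then $0\leq\psi+u\leq1$.
\end{lem}

\begin{proof}
We use the continuity method along the multiples of $b$ between $0$ and $b$. Constants in this proof may depend on all the data. The equation reads
\begin{align}\label{1.5}
a^{ij}(\beta)\nabla_i\beta_j=\vartheta u+X(U),\qquad a^{ij}=\partial X^i/\partial\beta_j.
\end{align}
The matrix $a^{ij}$ is symmetric and positive, with eigenvalue $|X|/s$ on $e^\perp$. For large $s$, it is $O(s^{-1})$ and its derivative in $\beta$ is $O(s^{-2})$. As $\vartheta>0$, the linearization is invertible. The maximum principle bounds $u$ and gives the last assertion.

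Consider a maximum point of $s$, and assume that $s$ is large there. At this point $\nabla_e\beta=i_e\,db=O(1)$. Commuting derivatives, one finds
\begin{align*}
a^{ij}\nabla_e\nabla_i\beta_j=a^{ij}\nabla_i\nabla_js-s^{-1}a^{ij}\langle\nabla_i\beta,\nabla_j\beta\rangle+O(1)\leq C-cs^{-2}|\nabla\beta|^2.
\end{align*}
Differentiating (\ref{1.5}) along $e$ now gives
\begin{align*}
\vartheta(s-b(e))\leq C-cs^{-2}|\nabla\beta|^2+Cs^{-2}|\nabla\beta|\leq C'.
\end{align*}
Thus $du$ is bounded and (\ref{1.5}) is uniformly elliptic. The higher estimates follow from \cite[Chapters 6 and 13]{GT}.
\end{proof}

\begin{lem}\label{t1.3}
If $g'^{-1}=g^{-1}-S$, with $S$ symmetric and $|S|_g\leq1/2$, then
\begin{align*}
F(g',\mu)\geq F(g,\mu)-\int\langle\Ric_\mu,S\rangle\,d\mu-C_n\int|\nabla S|^2d\mu.
\end{align*}
\end{lem}

\begin{proof}
Let $\Gamma$ be the difference of the two Levi-Civita connections, so that $|\Gamma|\leq C_n|\nabla S|$. As $\mu$ is fixed, the weighted Ricci tensors are related by
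\begin{align*}
(\Ric'_\mu)_{ij}=(\Ric_\mu)_{ij}+(\dv_\mu\Gamma)_{ij}-\Gamma^a_{ib}\Gamma^b_{aj},
\end{align*}
where the divergence is taken on the upper index. Contract with $g^{-1}-S$ and integrate by parts.
\end{proof}

\subsection{The case of finitely many one forms}\label{s1.2}

Let $b=(b_1,\dots,b_N)$ be smooth one forms with $|db_\alpha|_g\leq\eta$, where $\eta>0$. We call $(g',b')$ a modification of $(g,b)$ if $g'\geq g$ and each $b'_\alpha-b_\alpha$ is exact. The bound $\eta$ persists under modifications.

\begin{prop}\label{t1.4}
If $|b_\alpha|_g\leq1$ for all $\alpha$, then there is a modification with $|b'_\alpha|_{g'}\leq1/2$ for all $\alpha$ and $\lambda(g')\geq\lambda(g)-C_n\eta^2$.
\end{prop}

We will penalize the part of $b$ above a threshold $\kappa$, and raise the penalty gradually. We say that $(g,b)$ verifies $\mP(A,\kappa,\Lambda)$ if there are a smooth function $w\geq0$ and a smooth symmetric two tensor $\Pi\geq0$ such that
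\begin{gather}
b_\alpha(v)\leq\kappa|v|_g+w+\Pi(v,v)\qquad\text{for all $\alpha$ and all }v\in TM,\label{1.6}\\
\lambda\left(g,A(w+\tr_g\Pi)\right)\geq\Lambda.\label{1.7}
\end{gather}
By rescaling $v$, one gets from (\ref{1.6}) that
\begin{align}\label{1.8}
b_\alpha(v)\leq\kappa|v|_g+\delta w+\delta^{-1}\Pi(v,v)\qquad\text{for all }\delta>0.
\end{align}
If $\beta=b_\alpha+du$ is given by Lemma \ref{t1.2}, then $\tr_{g'}\Pi=\tr_g\Pi-\Pi(X,X)$, and (\ref{1.8}) with $\delta=2\vartheta/A$ gives
\begin{align}\label{1.9}
2X(H)=2\vartheta(\beta-b_\alpha)(X)\geq2\vartheta|X|(s-\kappa)-\frac{4\vartheta^2}Aw-A\,\Pi(X,X).
\end{align}

For $A_1>0$, set
\begin{align}\label{1.10}
t=\frac{320(n+1)}{A_1},\qquad\ep=(\eta^2t)^{1/8}.
\end{align}
The following result is proved in Section \ref{s1.3}.

\begin{prop}\label{t1.5}
Assume that $\ep\leq c_n$. There is $\theta\in(0,1)$, depending only on $n,N,\eta,A_1$, such that for $A\in[A_1,2A_1]$ and $\kappa\in[\frac1{40},\frac1{20}]$, any $(g,b)$ verifying $\mP(A,\kappa,\Lambda)$ has a modification verifying
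\begin{align*}
\mP\left((1+\theta/2)A,\ \kappa+2\theta\ep,\ \Lambda-C_n\theta\eta^2\ep^2\right).
\end{align*}
\end{prop}

\begin{proof}[Proof of Proposition \ref{t1.4}]
Taking $w=1$ and $\Pi=g$, one sees that $(g,b)$ verifies $\mP(A_0,\frac1{40},\lambda(g)-(n+1)A_0)$ for any $A_0>0$. At most $3/\theta$ applications of Proposition \ref{t1.5} take $A$ from $A_1$ to $2A_1$. They raise $\kappa$ by at most $6\ep$ and lower $\Lambda$ by at most $C_n\eta^2\ep^2$. Do this for $A_1=2^jA_0$, $j=0,1,\dots$. The corresponding $\ep_j$ form a decreasing geometric sequence. If $A_0/\eta^2$ is a sufficiently large dimensional constant, then $\ep_0\leq c_n$ and $6\sum\ep_j\leq\frac1{40}$. Thus, for arbitrarily large $A$, some modification verifies $\mP(A,\frac1{20},\Lambda)$ with $\Lambda=\lambda(g)-C_n\eta^2$. We denote it again by $(g,b)$, and choose $m$ with $k^{g,m}\geq\Lambda+A(w+\tr_g\Pi)$.

Let $\xi$ be smooth, with $\xi=0$ on $[0,\frac1{10}]$, $\xi=1$ on $[\frac15,\infty)$ and $0\leq\xi'\leq11$. For $0<L<1$, take $q=L^2+4\xi^2$. One checks that
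\begin{align*}
r\leq1+\tfrac12s^3q'\leq\tfrac32,\qquad s/W\leq\tfrac12,\qquad|X|\geq\xi/6,\qquad5q+2sq'\leq5L^2+60\xi.
\end{align*}
Moreover $|X|\leq L$ where $s\leq\frac1{10}$. Apply Lemma \ref{t1.2} to $b_1$ with $\vartheta=3600\eta^2$, so that $2\vartheta|X|(s-\frac1{20})\geq60\xi\eta^2-\vartheta L$. By (\ref{1.3}) and (\ref{1.9}),
\begin{align*}
k^{g',m}-A\tr_{g'}\Pi\geq k^{g,m}-A\tr_g\Pi-\frac{4\vartheta^2}Aw-2\vartheta L.
\end{align*}
Repeat this for $b_2,\dots,b_N$, each time in the current metric. All the resulting forms have norm at most $1/2$ in the final metric $g'$. If $A^2\geq4N\vartheta^2$, then $k^{g',m}\geq\Lambda-2N\vartheta L$. It remains to take $L$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t0.3}]
By Hodge theory, the coclosed parts of the forms $a$ in question are bounded in $W^{1,p}$ for $p>n$. They are thus precompact in $C^0$. So there are finitely many such forms $a_1,\dots,a_N$ such that each $a$ is within $K/2$ of one of them, up to an exact form. Choose $l\geq0$ with $|a_\alpha|_g\leq2^lK$. For $j=l,\dots,0$, apply Proposition \ref{t1.4} to the current forms divided by $2^jK$, with $\eta=(2^jK)^{-1}$. The final forms have norm at most $K/2$, and the total loss in $\lambda$ is at most $C_nK^{-2}$.
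\end{proof}

\subsection{Proof of Proposition \ref{t1.5}}\label{s1.3}

In this subsection, $C$ and $c$ denote positive constants depending only on $n,N,\eta,A_1$. In particular, they do not depend on the geometry of $M$. Fix $m$ with $k^{g,m}\geq\Lambda+A(w+\tr_g\Pi)$. Fix a smooth convex function $\varphi$ which vanishes on $[0,\kappa]$ and satisfies
\begin{align*}
0\leq\varphi'\leq1,\qquad\varphi''\leq2/\ep,\qquad\varphi(s)\geq s-\kappa-\ep.
\end{align*}
Let $J$ be the least integer with $N2^{-J/2}\leq\ep^6$, and set $\tau_j=2^{-j}t$. Let $L>0$ be small.

\medskip
\noindent{\bf Step 1: regularization.}
We construct metrics $g=g_0\leq g_1\leq\dots\leq g_{N'}=g_*$. At the $i$-th stage we choose a one form $b_i$ and numbers $t_i,L_i>0$. We apply Lemma \ref{t1.2} on $(M,g_{i-1},m)$ with $q=L_i^2$ and $\vartheta=L_i/t_i$. This gives $u_i$ and $\beta_i=b_i+du_i$, and (\ref{1.2}) gives $s_i,W_i,X_i$ and $g_i$.

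For $i\leq N$, we use the given $b_i$, with $t_i=t$ and $L_i=L$. With $p=\ep^{-10}\log(N+1)$, we then set, for $1\leq\alpha\leq N$,
\begin{align*}
x_\alpha=\varphi(|\beta_\alpha|_{g_N})-\ep,\qquad\zeta=\frac1p\log\Big(1+\sum_\alpha e^{px_\alpha}\Big),\qquad\psi_\alpha=e^{p(x_\alpha-\zeta)}.
\end{align*}
Thus $\zeta>0$, $\psi_\alpha>0$ and $\sum\psi_\alpha\leq1$. A probability vector with $N+1$ entries has entropy at most $\log(N+1)$. Hence
\begin{align}\label{1.11}
|\beta_\alpha|_{g_N}\leq\kappa+2\ep+\zeta,\qquad\zeta\leq\sum_\alpha\psi_\alpha x_\alpha+\ep^{10}.
\end{align}

For nonempty $I\subset\{1,\dots,N\}$, put $\psi_I=\sum_{\alpha\in I}\psi_\alpha$. For each such $I$ and each $0\leq j<J$, we make two more stages. The first has $b_i=d\psi_I$ and $t_i=\tau_j$, and we put $v_{I,j}=\psi_I+u_i$. The second has $b_{i+1}=dv_{I,j}$ and $t_{i+1}=\tau_j/2$, and we put $v'_{I,j}=v_{I,j}+u_{i+1}$. These functions take values in $[0,1]$. The numbers $L_i$, $i>N$, will be decreasing fixed multiples of $L$.

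Set
\begin{align*}
E_i=W_i^{-2}\left|\nabla^{g_{i-1}}\beta_i\right|_{g_i}^2+u_i^2+\frac{s_i^2}{W_i},\qquad G_i=1+E_1+\dots+E_i.
\end{align*}
We claim that
\begin{align}\label{1.12}
|\beta_l|_{g_i}^2+|\nabla^{g_i}\beta_l|_{g_i}^2\leq CG_i\qquad\text{for }l\leq i.
\end{align}
The bound on the first term is clear. Put $\gamma=L_i\beta_i$. If $\xi$ is a one form and $Z$ is its $g_i$-dual, the Koszul formula gives
\begin{align*}
\nabla^{g_{i-1}}\xi-\nabla^{g_i}\xi=W_i^{-2}\langle\gamma,\xi\rangle_{g_{i-1}}\,{\rm Sym}(\nabla^{g_{i-1}}\gamma)-{\rm Sym}(i_Zd\gamma\otimes\gamma).
\end{align*}
For $\xi=\beta_l$ with $l\leq i$, one has $|Z|_{g_i}\leq1/L_i$, so the last term has $g_i$-norm at most $C$. If $l<i$, then $|\xi|_{g_{i-1}}\leq1/L_i$, and the first term on the right has $g_i$-norm at most $\sqrt{E_i}$. If $l=i$, that term equals $(1-W_i^{-2}){\rm Sym}(\nabla^{g_{i-1}}\beta_i)$. This proves (\ref{1.12}) by induction. In particular, $|b_i|_{g_{i-1}}^2\leq CG_{i-1}$ for $i>N$.

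By (\ref{1.4}) and (\ref{1.9}), the $i$-th stage with $i\leq N$ changes $k^{g,m}-A\tr_g\Pi$ by at least $cL^2E_i-CL^2(1+w)$. For $i>N$, one has $db_i=0$ and
\begin{align*}
2X_i(\dv_mX_i)\geq\frac{L_i^2}{t_i}\Big(\frac{s_i^2}{W_i}-|b_i|_{g_{i-1}}^2\Big),
\end{align*}
so the change is at least $cL_i^2E_i-CL_i^2G_{i-1}$. We choose the ratios $L_i/L$ successively so small that each of these losses is at most half of the preceding gain. Write $G=G_{N'}$. By (\ref{1.1}), any probability measure $\mu=e^hm$ satisfies
\begin{align}\label{1.13}
F(g_*,\mu)-A\int(w+\tr_{g_*}\Pi)\,d\mu\geq\Lambda+c_1L^2\mG-C_1L^2\Big(1+\int w\,d\mu\Big),
\end{align}
where $c_1,C_1$ are constants of the above kind and
\begin{align*}
\mG=\int\left(G+L^{-2}|dh|_{g_*}^2\right)d\mu\geq1.
\end{align*}

\medskip
\noindent{\bf Step 2: a Bochner inequality.}
From now on, norms and connections are those of $g_*$, vectors are identified with one forms, and all integrals are taken with respect to $\mu$. Put $\Delta_m=\dv_m\nabla$ and $\mR_\tau=(1-\tau\Delta_m)^{-1}$. This operator preserves positivity and constants, and it does not depend on $\mu$. We only use $\tau\in\{\tau_0,\dots,\tau_J\}$.

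Let $\varrho^2=1+\sum_{i\leq N'}|\beta_i|^2\leq CG$. For large $T$, take a function $\chi$ of $\varrho$, with values in $[0,1]$, such that
\begin{align}\label{1.14}
\chi=1\ \text{ if }\varrho\leq T,\qquad\chi=0\ \text{ if }\varrho\geq T^2,\qquad|d\chi|\leq\frac{C\sqrt G}{\varrho\log T}.
\end{align}
Constants which also depend on $T$ are written $C_T$. We write $o(\mG)$ for a quantity bounded in absolute value by $\delta(T,L)\mG$, where the function $\delta$ depends only on $n,N,\eta,A_1$ and $\lim_{T\to\infty}\limsup_{L\to0}\delta(T,L)=0$. As $\mu\{\varrho\geq T\}\leq C\mG/T^2$, one has
\begin{align}\label{1.15}
\int(1-\chi)|y|=o(\mG)\qquad\text{whenever }\int y^2\leq C\mG.
\end{align}

Let $0\leq\psi\leq1$ be smooth and $z=\mR_\tau\psi$. For any smooth function $y$,
\begin{align*}
\int y(\psi-z)=\tau\int\langle dy+y\,dh,dz\rangle.
\end{align*}
Taking first $y=z$, one gets
\begin{align}\label{1.16}
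\int|dz|^2\leq\frac2\tau+L^2\mG,\qquad\int y(\psi-z)=\tau\int\langle dy,dz\rangle+o(\mG)\quad\text{if }|y|\leq C_T.
\end{align}
In particular, $\int z=\int\psi+o(\mG)$.

One has $g_{i-1}=g_*-\sum_{l\geq i}L_l^2\beta_l\otimes\beta_l$. Hence on $\{\varrho\leq T^2\}$, for small $L$,
\begin{align*}
X_i/L_i=\beta_i+L^2\sum_la_{il}\beta_l,
\end{align*}
where the $a_{il}$ are smooth functions of the inner products of the $\beta$'s, with $|a_{il}|\leq C_T$ and $|da_{il}|\leq C_T\sqrt G$. Take divergences and solve the resulting linear system. This gives
\begin{align}\label{1.17}
\left|\dv_m\beta_i-u_i/t_i\right|\leq C_TL^2\sqrt G\qquad\text{on }\{\varrho\leq T^2\}.
\end{align}

We call a smooth symmetric two tensor $S\geq0$ admissible if it does not depend on $\mu$, and if $|S|\leq C_T$ and $\int|\nabla S|^2\leq C_T\mG$ for all $\mu$.

\begin{lem}\label{t1.6}
Let $\phi$ be smooth and convex, vanishing near $0$, with $0\leq\phi'\leq1$ and $\phi''(s)+\phi'(s)/s\leq C_T$. Let $0\leq\psi\leq1$ be smooth and independent of $\mu$. For $i\leq N'$, put $z=\mR_{t_i}\psi$ and write $\beta_i=se$ with $|e|=1$. Then $S=t_i\chi z\,s\phi'(s)\,e\otimes e$ is admissible, and
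\begin{multline*}
\int\chi\psi\phi+\int\langle\Ric_\mu,S\rangle\leq\int\chi z\left(\phi-s\phi'+\phi'\,b_i(e)\right)\\
+t_i\int\left(|db_i|\,|dz|+C_nz\,(\phi''+\phi'/s)\,|db_i|^2\right)+o(\mG),
\end{multline*}
where $\phi$ and its derivatives are evaluated at $s$.
\end{lem}

\begin{proof}
Admissibility follows from (\ref{1.12}), (\ref{1.14}) and (\ref{1.16}). Write $\beta=\beta_i$, $\omega=db_i$ and $Z=\chi z\phi'e$. The weighted Bochner formula reads
\begin{align}\label{1.18}
\int\langle\Ric_\mu,S\rangle=t_i\int\dv_\mu Z\,\dv_\mu\beta-t_i\int\nabla_aZ^b\,\nabla_b\beta^a.
\end{align}
Since $Z$ is a multiple of $\beta$, (\ref{1.17}) gives $\int(\dv_\mu Z)^2\leq C_T\mG$. By (\ref{1.17}) again, the first term on the right side of (\ref{1.18}) is
\begin{align*}
\int u_i\dv_\mu Z+o(\mG)=-\int\chi z\phi'\,(s-b_i(e))+o(\mG).
\end{align*}
The Hessian of $\beta\mapsto\phi(|\beta|)$ has the nonnegative eigenvalues $\phi''$ and $\phi'/s$. Using $\nabla_b\beta_a=\nabla_a\beta_b-\omega_{ab}$ and completing a square, one finds
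\begin{align*}
\nabla_aZ^b\,\nabla_b\beta^a\geq\langle d(\chi z),d\phi\rangle-|\omega|\,|d(\chi z)|-C_n\chi z(\phi''+\phi'/s)|\omega|^2.
\end{align*}
As $\phi\leq\varrho$, (\ref{1.14}) shows that $|\omega|\,|d\chi|$, $|d\chi|\,|d\phi|$ and $\phi\,|d\chi|\,|dz|$ have integrals $o(\mG)$. So we may replace $|d(\chi z)|$ by $|dz|$, and $\langle d(\chi z),d\phi\rangle$ by $\langle dz,d(\chi\phi)\rangle$. Now use (\ref{1.16}) with $y=\chi\phi$.
\end{proof}

\medskip
\noindent{\bf Step 3: an estimate independent of $N$.}
Set $\Psi=\int\sum_\alpha\psi_\alpha$.

\begin{lem}\label{t1.7}
There is an admissible $S'$ such that
\begin{align*}
\sum_\alpha\int|d\mR_t\psi_\alpha|+\int\langle\Ric_\mu,S'\rangle\leq C_nt^{-1/2}\left(\ep^{-2}\Psi+\ep^6\right)+o(\mG).
\end{align*}
\end{lem}

\begin{proof}
We will use the resolvent identity
\begin{align}\label{1.19}
\mR_\tau=\tfrac12\mR_{\tau/2}\mR_\tau+\tfrac12\mR_{\tau/2}.
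\end{align}
It shows that $\mR_{\tau/2}\leq2\mR_\tau$ on nonnegative functions.

Fix $j<J$, and put $\tau=\tau_j$, $z_I=\mR_\tau\psi_I$ and $z'_I=\mR_{\tau/2}z_I$. By (\ref{1.17}), the function $y=v_{I,j}-z_I$ satisfies $|y-\tau\Delta_my|\leq C_TL^2\sqrt G$ on the support of $\chi$. Multiply by $\chi^2y$ and integrate. As $|y|\leq1$, one gets
\begin{align*}
\int\chi^2\left(y^2+|dy|^2\right)\leq C\int\left(|d\chi|^2+|dh|^2\right)+o(\mG)=o(\mG).
\end{align*}
The same holds for $y'=v'_{I,j}-z'_I$, whose equation has the additional source term $y$. Since $\mG\geq1$,
\begin{align}\label{1.20}
\int\chi\left(|dv_{I,j}-dz_I|+|dv'_{I,j}-dz'_I|\right)=o(\mG).
\end{align}

Choose a smooth partition of unity $(\pi_I)$ with $\max_I|dz'_I|\leq\sum_I\pi_I|dz'_I|+1/T$. Put $\gamma_I=\mR_\tau\pi_I$, so that $\sum\gamma_I=1$. Apply Lemma \ref{t1.6} to the exact form $dv'_{I,j}$, with $\psi=\pi_I$ and with $\phi(s)\geq s-1/T$. Note that $\phi-s\phi'\leq0$. Summing over $I$, and using (\ref{1.15}) and (\ref{1.20}), one gets an admissible $S_j$ with
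\begin{align}\label{1.21}
\int\max_I|dz'_I|+\int\langle\Ric_\mu,S_j\rangle\leq2\sum_I\int\gamma_I|dz_I|+o(\mG).
\end{align}

By convexity of $x\mapsto x^{3/2}$,
\begin{align*}
(1-\tau\Delta_m)z_I^{3/2}+\tfrac34\tau z_I^{-1/2}|dz_I|^2\leq\psi_I^{3/2}\leq\sum_\alpha\psi_\alpha.
\end{align*}
Two integrations by parts give $\int\gamma_I(1-\tau\Delta_m)z_I^{3/2}=\int\pi_Iz_I^{3/2}+o(\mG)$. Together with $z_I\leq\mR_\tau\sum_\alpha\psi_\alpha$, this yields
\begin{align*}
\sum_I\int\gamma_I\left(\tau z_I^{-1/2}|dz_I|^2+z_I\right)\leq3\Psi+o(\mG).
\end{align*}
By Young's inequality, $\sqrt\tau\,|dz_I|\leq\ep^{-2}(\tau z_I^{-1/2}|dz_I|^2+z_I)+\ep^6$. So the right side of (\ref{1.21}) is at most
\begin{align*}
2\tau_j^{-1/2}\left(3\ep^{-2}\Psi+\ep^6\right)+o(\mG).
\end{align*}

Now $z'_I=\sum_{\alpha\in I}z'_{\{\alpha\}}$. At each point and for each vector of an orthonormal basis, sort the indices $\alpha$ by the sign of the derivative of $z'_{\{\alpha\}}$. This shows that
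\begin{align*}
\sum_\alpha|dz'_{\{\alpha\}}|\leq2n\max_I|dz'_I|.
\end{align*}
Finally, iterating (\ref{1.19}) gives
\begin{align*}
\mR_t=\sum_{j<J}2^{-j-1}\mR_{\tau_j/2}\mR_{\tau_j}+2^{-J}\mR_{\tau_J}.
\end{align*}
By (\ref{1.16}), the last term contributes at most $2N2^{-J/2}t^{-1/2}+o(\mG)$ to $\sum_\alpha\int|d\mR_t\psi_\alpha|$. As $\sum2^{-j}\tau_j^{-1/2}\leq4t^{-1/2}$, the lemma holds with $S'=n\sum_{j<J}2^{-j}S_j$.
\end{proof}

\begin{lem}\label{t1.8}
If $\ep\leq c_n$, there is an admissible $S$ such that
\begin{align*}
\int\zeta+\int\langle\Ric_\mu-A\Pi,S\rangle\leq\frac1{8(n+1)}\int w+C_n\ep^{10}+o(\mG).
\end{align*}
\end{lem}

\begin{proof}
Apply Lemma \ref{t1.6} to $\beta_\alpha$, with $\phi=\varphi$, $\psi=\psi_\alpha$ and $z_\alpha=\mR_t\psi_\alpha$. Call the resulting tensor $S_\alpha$. Let $\delta=1/(8(n+1))$, so that $At\kappa\geq1/\delta$ by (\ref{1.10}). One has $\varphi\leq(s-\kappa)\varphi'$, and $\varphi'=0$ for $s\leq\kappa$. Thus (\ref{1.8}) gives
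\begin{align*}
\chi z_\alpha\left(\varphi-s\varphi'+\varphi'b_\alpha(e)\right)\leq\chi z_\alpha\varphi'\left(\delta w+\delta^{-1}\Pi(e,e)\right)\leq\delta z_\alpha w+\langle A\Pi,S_\alpha\rangle.
\end{align*}
Put $S=\sum S_\alpha+t\eta S'$. We sum over $\alpha$ and use Lemma \ref{t1.7}, together with $\sum z_\alpha\leq1$, $\varphi''+\varphi'/s\leq C_n/\ep$ and $\eta\sqrt t=\ep^4$. The result is
\begin{align*}
\sum_\alpha\int\chi\psi_\alpha\varphi(|\beta_\alpha|)+\int\langle\Ric_\mu-A\Pi,S\rangle\leq\delta\int w+C_n\ep^2\Psi+C_n\ep^{10}+o(\mG).
\end{align*}
On the support of $\chi$, the norms of $\beta_\alpha$ for $g_N$ and $g_*$ differ by at most $C_TL^2$. Everywhere, $|\beta_\alpha|_{g_N}^2\leq G$. So (\ref{1.11}) and (\ref{1.15}) give
\begin{align*}
\int\zeta\leq\sum_\alpha\int\chi\psi_\alpha\varphi(|\beta_\alpha|)-\ep\Psi+\ep^{10}+o(\mG).
\end{align*}
The lemma follows once $C_n\ep^2\leq\ep$.
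\end{proof}

\medskip
\noindent{\bf Step 4: the modification.}
Set $\theta=C_2L^2$, where the constant $C_2$ is fixed so that $C_1L^2\leq\theta A_1\min\{\frac14,\ep^{10}\}$. For small $L$, define
\begin{align*}
g'^{-1}&=g_*^{-1}-2(n+1)\theta A\,S,&b'_\alpha&=(1-\theta)b_\alpha+\theta\beta_\alpha,\\
w'&=(1-\theta)w+\theta\zeta,&\Pi'&=(1-\theta)\Pi+\theta\zeta g_*.
\end{align*}
Then $(g',b')$ is a modification of $(g,b)$. By (\ref{1.11}) and $|v|\leq1+|v|^2$, the new data satisfy (\ref{1.6}) with $\kappa+2\theta\ep$ in place of $\kappa$. The new potential $V'=(1+\theta/2)A(w'+\tr_{g'}\Pi')$ satisfies
\begin{align*}
V'\leq A(w+\tr_{g_*}\Pi)-\tfrac12\theta Aw+2(n+1)\theta A\left(\zeta-\langle A\Pi,S\rangle\right).
\end{align*}
From (\ref{1.13}) and Lemmas \ref{t1.3} and \ref{t1.8}, one gets for every $\mu$ that
\begin{align*}
F(g',\mu)-\int V'\geq\Lambda-C_n\theta A\ep^{10}+L^2\left(c_1\mG-o(\mG)\right).
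\end{align*}
Choose $T$ large and then $L$ small, so that the last bracket is nonnegative. These choices depend only on $n,N,\eta,A_1$. Since $A\ep^8\leq C_n\eta^2$, Proposition \ref{t1.5} follows. \qed

\subsection{Integral cycles of small real flat norm}\label{s1.4}

Let $E=\mathbf R^d$ with the maximum norm. All chains in $E$ are polyhedral, with real coefficients unless they are called integral. The measure $\|P\|$ and the mass $\bM(P)$ of a $k$-chain $P$ are defined by the Hausdorff measure of the norm. The coarea inequality holds with a constant depending only on $k$. So does the cone inequality $\bM(x*P)\leq Cr\bM(P)$, for $P$ supported in $B(x,r)$. For $\rho>0$, set
\begin{align*}
\bF_\rho(P)=\inf\{\rho\bM(R)+\bM(S):P=R+\partial S\}.
\end{align*}
By slicing with the distance to the support of $P$, one may take $R$ and $S$ within distance $\rho$ of this support, at the cost of a factor depending only on $k$.

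\begin{prop}\label{t1.9}
For each $k\geq0$ there are $c_k,C_k>0$, independent of $d$, with the following property. Any integral $k$-cycle $Z$ with $\bF_\rho(Z)\leq c_k\rho^{k+1}$ bounds an integral chain $P$ which lies within distance $C_k\rho$ of the support of $Z$ and satisfies $\bF_\rho(P)\leq C_k\rho\,\bF_\rho(Z)$.
\end{prop}

We first record a statement whose constants do depend on $d$.

\begin{lem}\label{t1.10}
Let $\rho\leq1$, and let $Z=R_1+\partial S_1=R_2+\partial S_2$ be an integral $k$-cycle. Assume that $\rho\|R_1\|+\|S_1\|$ gives mass at most $c(d)\rho^{k+1}$ to every ball of radius $\rho$. Then $Z$ bounds an integral chain $P$, within distance $C(d)\rho$ of its support, with $\bF_1(P)\leq C(d)(\rho\bM(R_2)+\bM(S_2))$.
\end{lem}

\begin{proof}
Apply the Federer--Fleming deformation \cite{FF60} for the cubical grid of side $\rho$. In each cell, choose a center of projection which is good for all the chains involved. One gets a chain map $\mathsf p$ to cellular chains and a chain homotopy $\mathsf h$ from it to the identity, both preserving integrality. On these chains, $\mathsf p$ and $\mathsf h$ multiply mass locally by at most $C(d)$ and $C(d)\rho$ respectively. The coefficients of $\mathsf pZ=\mathsf pR_1+\partial\mathsf pS_1$ are integers of absolute value less than one, so $\mathsf pZ=0$. Take $P=\mathsf hZ=\mathsf hR_2+S_2-\mathsf pS_2-\partial\mathsf hS_2$.
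\end{proof}

\begin{proof}[Proof of Proposition \ref{t1.9}]
We argue by induction on $k$. Constants $C$ depend only on $k$. We may assume that $\rho=1$ and $Z\neq0$. Write $Z=R+\partial S$, with $R,S$ within distance $1$ of the support of $Z$, and with $\delta=\bM(R)+\bM(S)\leq C\bF_1(Z)$. Define $a$ by $e^a=2^{k+3}$. We will choose $\ell$ large and then $c_k$ small.

We change $Z,R,S$ in stages $j=0,1,\dots$. At stage $j$, put
\begin{gather*}
\rho_j=2^{-j},\qquad\delta_j=\delta\rho_j^{k+2},\qquad\nu=\rho_j\|R\|+\|S\|,\\
\Phi_j(x)=\int e^{-|x-y|/(\ell\rho_j)}d\nu(y).
\end{gather*}
We will keep $\Phi_j\leq\delta_j$ on $E$. This holds at the start of stage $0$.

Suppose that $\nu(B(x,a\ell\rho_j))>e^{-a}\delta_j$ for some $x$. One has $\nu(B(x,2a\ell\rho_j))\leq e^{2a}\delta_j$. By the coarea inequality, there is a ball $B$ about $x$, of radius between $a\ell\rho_j$ and $2a\ell\rho_j$, such that the slices $\dot S=\partial(S|_B)-(\partial S)|_B$ and $\dot R=\partial(R|_B)$ satisfy
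\begin{align}\label{1.22}
\rho_j\bM(\dot R)+\bM(\dot S)\leq\frac{C\nu(B)}{\ell\rho_j}.
\end{align}
Let $k\geq1$. If $c_k$ is small, the induction hypothesis applies at scale $\rho_j$ to the integral cycle $\partial(Z|_B)=\dot R-\partial\dot S$. So this cycle bounds an integral chain $Q=R'+\partial S'$, where $R',S'$ lie within distance $C\rho_j$ of $B$ and
\begin{align}\label{1.23}
\rho_j\bM(R')+\bM(S')\leq C\nu(B)/\ell.
\end{align}
If $k=0$, take $Q=R'=S'=0$. In that case the total multiplicity of $Z|_B$ is an integer of absolute value at most $\bM(R|_B)+\bM(\dot S)<1$, hence is zero.

In both cases, subtract from $Z$ the integral cycle
\begin{align*}
Z_B=Z|_B-Q=R_B+\partial S_B,\qquad R_B=R|_B-\dot S-R',\quad S_B=S|_B-S',
\end{align*}
and subtract $R_B,S_B$ from $R,S$. This removes $\nu|_B$ from $\nu$. By (\ref{1.22}) and (\ref{1.23}), if $\ell$ is large, it adds mass at most $\frac12e^{-6a}\nu(B)$, all within $B(x,3a\ell\rho_j)$. Hence $\Phi_j$ does not increase anywhere, and $\nu(E)$ drops by at least $\nu(B)/2$. Moreover,
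\begin{align}\label{1.24}
\rho_j\bM(R_B)+\bM(S_B)\leq2\nu(B).
\end{align}
The cycle $Z_B$ bounds the integral chain $x*Z_B=x*R_B+S_B-\partial(x*S_B)$. For the fixed value of $\ell$, (\ref{1.24}) gives
\begin{align}\label{1.25}
\bF_1(x*Z_B)\leq C\nu(B).
\end{align}

Since $\nu(B)>e^{-a}\delta_j$, no such $x$ is left after finitely many removals. We then pass to the next stage. This is allowed because
\begin{align*}
\Phi_{j+1}(x)\leq\nu(B(x,a\ell\rho_j))+e^{-a}\Phi_j(x)\leq2e^{-a}\delta_j=\delta_{j+1}.
\end{align*}
The sum of $\nu(B)$ over all removals in all stages is at most $2\delta$.

We next control the supports. A center $x$ used at stage $j$ has $\Phi_j(x)\geq e^{-2a}\delta_j$ at the start of that stage. Let $D$ be its distance from the support of $\nu$ at that time. Then $\Phi_j(x)\leq2^{k+2}e^{-D/(2\ell\rho_j)}\delta_j$, by the bound on $\Phi_{j-1}$, or by the bound on $\nu(E)$ if $j=0$. So $D\leq6a\ell\rho_j$. Hence stage $j$ enlarges the support by at most $9a\ell\rho_j$, and all our chains stay within distance $C$ of the support of the original cycle.

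Let $Z_j$ be the cycle at the start of stage $j$. For $i\leq j$, (\ref{1.24}) gives
\begin{align*}
\bF_{\rho_j}(Z_j)\leq\rho_j\bM(Z_i)+2\sum_{\text{stages}\,\geq i}\nu(B).
\end{align*}
Thus $\bF_{\rho_j}(Z_j)\to0$. Also $\delta_j/\rho_j^{k+1}\to0$, so Lemma \ref{t1.10} applies to $Z_j$ for large $j$. It gives integral fillings of $Z_j$, within distance $C(d)\rho_j$ of its support, whose norms $\bF_1$ tend to zero. Add to one of them, with $j$ large, the cones $x*Z_B$ of the earlier stages. By (\ref{1.25}), the sum is the required chain $P$.
\end{proof}

\subsection{The case of an area decreasing map}\label{s1.5}

We use the following result of OpenAI. It is \cite[Theorem 1.1]{OA2} for $n\geq4$, and the main theorem of \cite{OA3} for $n=3$.

\begin{thm}\label{t1.11}
If $(M,g)$ is closed and connected, of dimension $n\geq3$, and $\lambda(g)\geq\sigma>0$, then there is a continuous map from $M$ to a simplicial complex of dimension at most $n-2$ all of whose fibers have diameter at most $C_n\sigma^{-1/2}$.
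\end{thm}

Let $f:M\to Y$ be as in Theorem \ref{t0.2}. After rescaling both metrics by the same factor, we may assume that $\sigma$ is a large dimensional constant, to be fixed below. It then suffices to prove that $\FR(f_*z)\leq C_n$.

By smoothing the distance functions to a fine net in $Y$, one gets a smooth $2$-Lipschitz map $\iota:Y\to E=\mathbf R^d$, for some $d$, with $|\iota(y)-\iota(y')|\geq d(y,y')-1$. Put $u=\iota\circ f$. By Whitney's duality \cite[Chapter V]{Wh57}, for a one chain $Z$ in $E$,
\begin{align}\label{1.26}
\bF_1(Z)=\sup_\alpha\int_Z\alpha.
\end{align}
Here $\alpha$ runs over the smooth one forms such that the integrals of $\alpha$ and of $d\alpha$ over any simplex are bounded by its mass. For these forms, $|u^*\alpha|_g$ is bounded by a constant $B$ depending on $f$. Since $f$ is area decreasing, $|d(u^*\alpha)|_g\leq C_n$. By Theorem \ref{t0.3}, there is a metric $g'$ with $\lambda(g')\geq\sigma/2$ such that
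\begin{align}\label{1.27}
\Big|\int_\gamma u^*\alpha\Big|\leq C_n\sigma^{-1/2}\,{\rm length}_{g'}(\gamma)
\end{align}
for all these $\alpha$ and all closed curves $\gamma$ in $M$.

Distances in $M$ now refer to $g'$. Apply Theorem \ref{t1.11} to $g'$, and pull back the open stars of a fine subdivision of the complex. This gives a finite open cover of $M$, of multiplicity at most $n-1$, by sets of diameter at most $D=C_n\sigma^{-1/2}$. Take a triangulation $\mathcal T$ of $M$ so fine that the closed star of each vertex $v$ lies in a member $O_v$ of the cover. Let $\mathcal K\supset\mathcal T$ be the complex whose simplices are the sets of vertices of $\mathcal T$ of diameter at most $2D$.

Choose a vertex $x_O$ in each member $O$ which occurs as some $O_v$. The map $v\mapsto x_{O_v}$ is a simplicial map $\mathcal T\to\mathcal K$ contiguous to the inclusion. It takes at most $n-1$ values on each simplex. Therefore
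\begin{align}\label{1.28}
H_j(\mathcal T;\mathbb A)\longrightarrow H_j(\mathcal K;\mathbb A)\quad\text{is zero for }j\geq n-1.
\end{align}

Let $\widehat u:M\to E$ be affine on the simplices of $\mathcal T$ and equal to $u$ at the vertices. We take $\mathcal T$ so fine that $\widehat u$ is within distance $1$ of $u$, that the images under $\widehat u$ of all simplices of positive dimension have mass at most $1/\sigma$, and that $u$ takes minimizing geodesics between adjacent vertices to curves of length at most $1/\sigma$. We extend $\widehat u$ to a chain map $\Theta$ from the $(n+1)$-skeleton of $\mathcal K$ to integral chains in $E$.

To an edge outside $\mathcal T$, assign a polygonal path closely approximating the image under $u$ of a minimizing geodesic. By (\ref{1.26}) and (\ref{1.27}), every triangle $\Delta$ of $\mathcal K$ then satisfies
\begin{align*}
\bF_1(\Theta(\partial\Delta))\leq C_n/\sigma.
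\end{align*}
Proceed by induction on the dimension of the simplices $\Delta$ outside $\mathcal T$, from $2$ to $n+1$. Let $\Theta(\Delta)$ be the filling of $\Theta(\partial\Delta)$ given by Proposition \ref{t1.9} with $\rho=1$. At each of these $n$ steps the bound $\bF_1\leq C_n/\sigma$ persists, with a larger $C_n$. So the construction is possible if $\sigma$ is large in terms of $n$. All the chains lie in the open $r$-neighborhood $\Omega$ of $\iota(Y)$, with $r=C_n$.

Integral polyhedral chains in $\Omega$ form a torsion free complex which computes the homology of $\Omega$, and $\widehat u$ is homotopic to $u$ in $\Omega$. Hence (\ref{1.28}) gives $u_*z=0$ in $H_j(\Omega;\mathbb A)$.

Finally, take a partition of unity $(\chi_i)$ on $\Omega$ subordinate to balls $B(\iota(y_i),r)$. The map $x\mapsto\sum_i\chi_i(x)\,d(y_i,\cdot)$ sends $\Omega$ into $\mathcal N_{2r+2}(Y)$. Its composition with $\iota$ is linearly homotopic, inside this neighborhood, to the embedding of Definition \ref{t0.1}. Thus $\FR(f_*z)\leq2r+2$, and Theorem \ref{t0.2} is proved. \qed

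\begin{thebibliography}{WWXZ}

\bibitem[BL96]{BL96} D. Bakry and M. Ledoux, L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator. {\it Invent. Math.} 123 (1996), 259--281.

\bibitem[FF60]{FF60} H. Federer and W. H. Fleming, Normal and integral currents. {\it Ann. of Math.} 72 (1960), 458--520.

\bibitem[GT]{GT} D. Gilbarg and N. S. Trudinger, {\it Elliptic Partial Differential Equations of Second Order}. Springer, 2001.

\bibitem[Gr83]{Gr83} M. Gromov, Filling Riemannian manifolds. {\it J. Differential Geom.} 18 (1983), 1--147.

\bibitem[Gr17]{Gr17} M. Gromov, A dozen problems, questions and conjectures about positive scalar curvature. arXiv:1710.05946.

\bibitem[Gr23]{Gr23} M. Gromov, Four lectures on scalar curvature. In {\it Perspectives in Scalar Curvature}, Vol. 1, World Scientific, 2023.

\bibitem[GH]{GH} M. Gromov and B. Hanke, Torsion obstructions to positive scalar curvature. arXiv:2112.04825.

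\bibitem[GL83]{GL83} M. Gromov and H. B. Lawson, Positive scalar curvature and the Dirac operator on complete Riemannian manifolds. {\it Publ. Math. IH\'ES} 58 (1983), 83--196.

\bibitem[Le94]{Le94} M. Ledoux, A simple analytic proof of an inequality by P. Buser. {\it Proc. Amer. Math. Soc.} 121 (1994), 951--959.

\bibitem[LM23]{LM23} Y. Liokumovich and D. Maximo, Waist inequality for 3-manifolds with positive scalar curvature. In {\it Perspectives in Scalar Curvature}, Vol. 2, World Scientific, 2023.

\bibitem[Ll98]{Ll98} M. Llarull, Sharp estimates and the Dirac operator. {\it Math. Ann.} 310 (1998), 55--71.

\bibitem[OA1]{OA1} OpenAI, Positive scalar curvature and uniform codimension-two width. Preprint, September 2026, github.com/openai/math.

\bibitem[OA2]{OA2} OpenAI, Spectral scalar curvature and uniform Urysohn width. Preprint, October 2026, github.com/openai/math.

\bibitem[OA3]{OA3} OpenAI, Spectral scalar curvature and Urysohn width in dimension three. Preprint, October 2026, github.com/openai/math.

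\bibitem[P02]{P02} G. Perelman, The entropy formula for the Ricci flow and its geometric applications. arXiv:math/0211159.

\bibitem[SY81]{SY81} R. Schoen and S.-T. Yau, Proof of the positive mass theorem. II. {\it Comm. Math. Phys.} 79 (1981), 231--260.

\bibitem[WWXZ]{WWXZ} G. Wang, J. Wang, Z. Xie and B. Zhu, Scalar-mean rigidity theorem and Llarull's theorem for nonspin manifolds. arXiv:2609.15907.

\bibitem[We05]{We05} S. Wenger, Isoperimetric inequalities of Euclidean type in metric spaces. {\it Geom. Funct. Anal.} 15 (2005), 534--554.

\bibitem[Wh57]{Wh57} H. Whitney, {\it Geometric Integration Theory}. Princeton Univ. Press, 1957.

\end{thebibliography}

\end{document}
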